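\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1}\ \ {\em #2}\medskip}
\newcommand{\pf}{\noindent{\em Proof}.\ \ }
\newcommand{\ok}{$\quad\Box$\medskip}

\begin{document}

\title{Finiteness theorem for singularities of generic obstacle problems in all dimensions with an application to necrotic tumors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the boundary value in an obstacle problem is raised, the contact set shrinks and its boundary must pass through singularities. Known results, in dimensions up to five, say that this happens only for a null set of values of the parameter. The purpose of this paper is to prove an analogue of Morse's theorem in every dimension $n\geqslant3$: for a generic smooth obstacle, the family of free boundaries over a compact parameter interval has only finitely many singular points in total, and all of them are nondegenerate. The main step is to bound the tangent cone of the set of singular configurations by means of the linearized equation and the Euclidean group. In the last section we apply the result to the interface of the necrotic core of a tumor.
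\end{abstract}

\section{Introduction}

Morse's theorem is one of the basic facts of differential topology. It states that a generic smooth function on a compact manifold has finitely many critical points, all nondegenerate. Its level sets thus form a family of smooth hypersurfaces which is interrupted finitely many times, each time at finitely many points. Sard's theorem holds for every smooth function but says much less, namely that almost every level set is smooth.

The same two questions arise for free boundaries. Let $\Omega\subseteq\R^n$ be a bounded smooth domain, $\kappa\geqslant0$ a constant and $g$ a positive smooth function on $\partial\Omega$. For a positive smooth function $f$ and $t>0$, let $u=u_{f,t}$ solve the obstacle problem
\begin{equation}\label{ob}
 \Delta u-\kappa u=f\chi_{\{u>0\}},\quad u\geqslant0\quad\mbox{in }\Omega,\qquad u=tg\quad\mbox{on }\partial\Omega .
\end{equation}
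Here $u$ is the height of the solution above an obstacle, and $f$ encodes the obstacle. For $\kappa=0$ this describes a membrane, and also the time-integrated pressure in a Hele-Shaw flow. By Caffarelli's theorem \cite{Caf1,Caf2}, the free boundary $\partial\{u>0\}\cap\Omega$ is smooth outside a closed set of singular points. Schaeffer \cite{Sch2} showed that this set can be very wild even when $f$ is smooth.

Another example is the nutrient concentration $\sigma$ in a necrotic tumor \cite{BC}:
\begin{equation}\label{tum}
 -\Delta\sigma+\sigma\geqslant0,\quad \sigma\geqslant\hat\sigma,\quad(-\Delta\sigma+\sigma)(\sigma-\hat\sigma)=0\quad\mbox{in }\Omega,\qquad \sigma=\bar\sigma\quad\mbox{on }\partial\Omega .
\end{equation}
Here $\bar\sigma$ is the nutrient supply, $\hat\sigma$ is the survival threshold, and $\{\sigma=\hat\sigma\}$ is the necrotic core. In his proof of the stability of the radial dormant tumor, Cui \cite{Cui} identified the regularity of the boundary of the core as the main difficulty, and established it for $\Omega$ close to a ball. For other shapes the core may break into pieces as $\bar\sigma$ grows. One would like to know how often this can happen.

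Earlier work concerns the question of Sard type. Schaeffer \cite{Sch1} conjectured that a generic free boundary has no singular point. For $f=1$ and $\kappa=0$, the absence of singular points for almost every $t$ was proved by Monneau \cite{Mon} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} for $n\leqslant4$, and recently by Kim \cite{Kim} for $n=5$. Franceschini and Zato\'n \cite{FZ} treated smooth $f$, and proved that a planar Hele-Shaw flow has countably many singular times. See also \cite{CKM} for the space-time geometry of that flow. For $n\geqslant3$ these results do not exclude uncountably many singular values of $t$, each with infinitely many singular points.

The purpose of this paper is to answer the question of Morse type. Let
$$
 \Sigma(f)=\{(y,t): y\mbox{ is a singular point of }u_{f,t}\}.
$$
Our result can be stated as follows: {\em Let $n\geqslant3$. For all $f$ in a dense $G_\delta$ set of positive smooth functions, and every compact interval $I\subseteq(0,\infty)$, the set $\Sigma(f)\cap(\Omega\times I)$ is finite and consists of nondegenerate points.} See Definition 2.1 and Theorem 5.4 for the precise statement. The set $\Sigma(f)$ is never empty, because the contact set cannot disappear through regular points. Unlike \cite{FRS,Kim}, we perturb $f$, and we make no assertion about a prescribed $f$.

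The proof rests on the invariance of the differential operator under rigid motions. Given two nearby singular configurations, we move one onto the other and study the difference. A three-circle inequality shows that its derivative, which solves the linearized equation, vanishes to high order. This places the tangent cone of the set of singular configurations in an explicit linear space. It follows that nondegenerate points are isolated and, by the area formula, that degenerate points are avoided generically. Two kinds of points of high order are removed beforehand, one by a rapidly oscillating perturbation of $f$ and the other by a dimension count.

Several tools are borrowed. The use of Almgren's frequency at singular points is due to Figalli and Serra \cite{FS}. Its truncated form and the higher order approximate solutions come from \cite{FRS,FZ}, and Section 2 is a version of that analysis with the uniformity we need. We use in an essential way the frequency gaps of Franceschini and Savin \cite{FSa} and the measure estimate of Focardi and Spadaro \cite{FoS}. The compactness arguments follow Simon \cite{Sim1,Sim2}, and the overall scheme is that of the Sard--Smale theorem \cite{Sma}.

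The paper is arranged as follows. Section 2 studies one solution near a singular point, and Section 3 the difference of two solutions. In Section 4 we remove the points of high order. Section 5 contains the main theorem, and Section 6 its application to (\ref{tum}).

\section{Singular points of the obstacle problem}

In this section we recall known facts, define nondegeneracy, and expand the solution at singular points of rank one.

\subsection{Basic concepts}

Throughout, $n\geqslant3$, $L=\Delta-\kappa$ and $\mathscr F=\{f\in C^\infty(\overline\Omega):f>0\}$. We write $x=(x',x_n)$, $\Pi=\{x_n=0\}$ and $\|v\|_\rho=(|B_\rho|^{-1}\int_{B_\rho}v^2)^{1/2}$. The contact set $\{u=0\}$ is denoted by $\Lambda$, and ``q.e.'' means outside a set of zero capacity. To {\em normalize} $u$ at $y$ in a frame $R\in O(n)$ is to replace $u$ and $f$ by $u(y+Rx)/f(y)$ and $f(y+Rx)/f(y)$. The equation is preserved, and $f(0)=1$ afterwards.

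Since $f+\kappa u$ is positive and Lipschitz, the following facts apply; see \cite{Bla,Caf2,KN,Mon,PSU}.

\smallskip
$(O1)$ The solution $u_{f,t}$ is locally $C^{1,1}$, increases with $t$, and is a locally Lipschitz function of $(f,t)$ in the sup norm. The set $\Lambda$ is compact in $\Omega$. These properties are locally uniform in $(f,t)$.

$(O2)$ Near a {\em regular} point the free boundary is a smooth hypersurface, with $\Lambda$ on one side. Every other free boundary point is {\em singular}. After normalizing at such a point, $\rho^{-2}u(\rho\,\cdot)\to p$ in $C^1_{\rm loc}$, where $p\geqslant0$ is a quadratic form with $\Delta p=1$. The rank of $p$ is called the {\em rank} of the point. Points of rank $\geqslant2$ lie in countably many $C^1$ manifolds of dimension $n-2$, so they form a set of zero capacity.

$(O3)$ If $(f_j,t_j)\to(f,t)$ and singular points $y_j$ of $u_{f_j,t_j}$ converge to $y$, then $y$ is singular for $u_{f,t}$. Let $u_j$ be normalized at $y_j$, and let $p$ be the blow-up at $y$. By Monneau's monotonicity formula, for each $\eps>0$ there is $\rho_0$ such that $|u_j-p|\leqslant\eps\rho^2$ in $B_\rho$ for all $\rho\leqslant\rho_0$ and all large $j$.

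$(O4)$ At a point of rank one, $u-p=O(|x|^{2+\alpha})$ for some $\alpha>0$; see \cite{FS} and \cite[Section 2]{FZ}. At such a point we choose the frame so that $p=x_n^2/2$.

\smallskip
A {\em Signorini solution} is a function $v\in H^1_{\rm loc}$ such that $-\Delta v$ is a nonnegative measure on $\Pi$, $v\geqslant0$ on $\Pi$, and $v\Delta v=0$. Even and odd always refer to $x_n$. Let $\cQ_\lambda$ be the set of even $\lambda$-homogeneous Signorini solutions with $\|q\|_1=1$. For $q\in\cQ_\lambda$ put $z_q=-\partial_nq(x',0+)\geqslant0$ and $Z_q=\{x\in\Pi:q=0\}$.

\smallskip
$(S1)$ The odd part of a Signorini solution is harmonic. The even part is a Signorini solution, and satisfies $C^{1,1/2}$ estimates up to $\Pi$. Almgren's frequency is nondecreasing, and is constant only for homogeneous solutions. In particular a nonzero solution does not vanish to infinite order \cite{AC,PSU}.

$(S2)$ $\cQ_\lambda$ is empty for $\lambda\in(2j,2j+1)$, $j\in{\mathbf N}$ \cite{FSa}. It consists of harmonic polynomials for $\lambda=2j$ \cite{GP}. Each $q\in\cQ_3$ has the form $-|x_n|(Q(x')-cx_n^2)$, with a nonzero quadratic form $Q\geqslant0$ \cite[Lemma 5.1 and Appendix B]{FRS}.

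$(S3)$ The set $Z_q\setminus\{z_q>0\}$ has zero capacity. Indeed, the relative boundary of $Z_q$ has locally finite $\mathcal H^{n-2}$ measure \cite[Theorem 1.1]{FoS}, and in the relative interior $z_q$ is analytic and not locally zero.

\smallskip
For $b\in\Pi$ let $R_b$ be the exponential of the skew matrix $x\mapsto(b\cdot x)e_n-x_nb$. The derivative of a normalized solution with respect to the base point, in the direction $h$, and the frame, in the direction $b$, is
$$
 Y_{h,b}=h\cdot\nabla u+(b\cdot x)\partial_nu-x_n\,b\cdot\nabla u-(h\cdot\nabla f(0))u .
$$

\stm{Definition 2.1}{Normalize $u$ at a singular point. Put $k=2$ if its rank is one and $k=1$ otherwise; when $k=1$ we always take $b=0$. The point is degenerate if $\|Y_{h,b}\|_\rho=O(\rho^{k+\alpha})$ as $\rho\to0$ for some $h\neq0$, $b\in\Pi$ and $\alpha>0$.}

For $k=1$, nondegeneracy thus means that no directional derivative of $u$ vanishes to an order greater than one, just as for a Morse function.

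Let $m\geqslant4$ be an integer, and $\psi$ a polynomial on $\Pi$ with $\psi(0)=|\nabla\psi(0)|=0$. In the variables $(x',x_n-\psi)$, solve $LU=f$ in formal power series with zero Cauchy data on $\{x_n=\psi\}$. Denote by $U_m[\psi,f]$ the part of degree $\leqslant m$. Then
\begin{equation}\label{U}
 U=U_m[\psi,f]=(x_n-\psi)^2\beta(x),\qquad\beta(0)=\tfrac12,\qquad LU-f=O(|x|^{m-1}).
\end{equation}
The coefficients of $U$ are polynomials in $\kappa$, the coefficients of $\psi$, and the Taylor coefficients of $f$ of order $\leqslant m-2$. Suppose $\psi$ is changed by a homogeneous polynomial $\psi_i$ of degree $i$, where $2\leqslant i\leqslant m-1$, plus terms of higher degree. Then $U$ changes by
\begin{equation}\label{change}
 P+O(|x|^{i+2}),
\end{equation}
where $P$ is the odd harmonic polynomial with $\partial_nP=-\psi_i$ on $\Pi$. Indeed, the lowest order term of the change is harmonic, and its Cauchy data can be read off on $\{x_n=\psi\}$.

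\subsection{Expansion at points of rank one}

\stm{Lemma 2.2}{Let $u_j$ be normalized solutions with uniformly Lipschitz right-hand sides $f_j$, and let $U_j=(x_n-\psi_j)^2\beta_j$ be as in $(\ref{U})$, with bounded degrees and coefficients. Let $\rho_j\to0$ and $0<A_j=o(\rho_j^2)$. Assume that $v_j=(u_j-U_j)(\rho_j\cdot)/A_j$ is bounded in $L^2(B_R)$, and that $S_j=\rho_j^2(f_j-LU_j)(\rho_j\cdot)/A_j$ converges locally uniformly to $\Delta\Phi$, where $\Phi$ is smooth and vanishes on $\Pi$. Put $\mu_j=\rho_j^2(f_j\chi_{\Lambda_j})(\rho_j\cdot)/A_j$.

Then $v_j$ is locally bounded and $\mu_j$ is bounded in $L^1_{\rm loc}$. A subsequence of $v_j$ converges strongly in $H^1_{\rm loc}(B_R)$ to some $v$, and $v-\Phi$ is a Signorini solution. If $\Phi=0$ and $v=q\in\cQ_\lambda$, then:

$(1)$ The sets $\Lambda_j/\rho_j$ eventually leave each compact subset of $B_R\setminus Z_q$.

$(2)$ If $w_j\rightharpoonup w$ in $H^1_{\rm loc}$ and $w_j\mu_j\to0$ in $L^1_{\rm loc}$, then $w=0$ q.e. on $Z_q$.}

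\pf We have $\Delta v_j=-\mu_j+S_j+\kappa\rho_j^2v_j$, and $v_j\leqslant0$ where $\mu_j>0$. So $|v_j|$ is a subsolution up to bounded terms. Hence $v_j$ is locally bounded in $L^\infty\cap H^1$, and $\mu_j$ in $L^1$. Let $v$ be a weak limit, and $\mu=\Delta\Phi-\Delta v\geqslant0$.

Suppose $x_j\in\Lambda_j/\rho_j$ and $x_j\to x$. The mean value inequality gives
$$
 0\geqslant-U_j(\rho_jx_j)/A_j=v_j(x_j)\geqslant|B_s|^{-1}\int_{B_s(x_j)}v_j-Cs^2 .
$$
As $A_j=o(\rho_j^2)$, it follows that $x\in\Pi$. Also $v(x)\leqslant0$ for the lower semicontinuous representative. This shows that $\mu$ is supported in $\Pi$, and proves (1).

Next, $v_j\geqslant0$ on the rescaled graphs of $\psi_j$, which tend to $\Pi$ in $C^1$. So $v\geqslant0$ on $\Pi$. Since $v_j\mu_j\leqslant0\leqslant v\mu$, for a test function $\zeta\geqslant0$ we have
$$
 \limsup\int\nabla v_j\cdot\nabla(\zeta v_j)\leqslant-\int\zeta v\Delta\Phi\leqslant\int\nabla v\cdot\nabla(\zeta v).
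$$
By lower semicontinuity equality holds. This gives strong convergence and $v\mu=0$. Finally,
$$
 \int\zeta|w_j|\mu_j=\int\nabla v_j\cdot\nabla(\zeta|w_j|)+o(1)\to2\int_\Pi\zeta|w|z_q ,
$$
and (2) follows from $(S3)$. \ok

\stm{Lemma 2.3}{Let $u$ be normalized at a singular point of any rank, $U=U_m[\psi,f]$, $v=u-U$ and $0<\vartheta\leqslant1$. Assume $|LU-f|\leqslant M\vartheta|x|^{m-3/2}$ in $B_{1/M}$, and that $M$ bounds $\kappa$, $\psi$, $\beta$ and the $C^{1,1}$ norm of $u$ there. Put
$$
 H(r)=\int_{\partial B_1}v(r\,\cdot)^2+\vartheta^2r^{2m}.
$$
There are $r_1,C>0$ depending only on $n,m,M$, and a number $\lambda\in[2,m]$, such that
$$
 H(s)\leqslant C(s/r)^{2\lambda}H(r)\quad(s\leqslant r\leqslant r_1),\qquad\lim_{r\to0}H(sr)/H(r)=s^{2\lambda}\quad(s>0).
$$}

\pf We have $\Delta v=-f\chi_\Lambda+e$ with $|e|\leqslant\kappa|v|+M\vartheta|x|^{m-3/2}$. Let $V=(v,\vartheta\Upsilon)$, where $\Upsilon$ is a homogeneous harmonic polynomial of degree $m$ with unit norm in $L^2(\partial B_1)$. Then $\bar H:=\int_{\partial B_r}|V|^2=r^{n-1}H$. Put
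$$
 D=\int_{B_r}|\nabla V|^2,\quad W=\int_{B_r\cap\Lambda}fU,\quad\phi=\frac{rD}{\bar H},\quad\omega=\frac{rW}{\bar H},\quad J=\frac{rH'}{2H}.
$$
The inequality $\int_{B_r}|V|^2\leqslant Cr\bar H(1+\phi)$ gives $\int_{B_r}e^2\leqslant Cr^{-2}\bar H(1+\phi)$. Since $v=-U$ on $\Lambda$,
$$
 J=\frac r{\bar H}\int_{\partial B_r}V\cdot\partial_rV=\phi+\omega+O(\sqrt r(1+\phi)).
$$
The field $X=x+(x'\cdot\nabla\psi-\psi)e_n$ satisfies $X\cdot\nabla(x_n-\psi)=x_n-\psi$. Hence $X\cdot\nabla U=(2+O(|x|))U$. As $\nabla v=-\nabla U$ on $\Lambda$, Rellich's identity with the field $X$ gives
$$
 (1+O(r))rD'=2r\int_{\partial B_r}|\partial_rV|^2+(n-2+O(r))D-(4+O(r))W-2\int_{B_r}(X\cdot\nabla v)e .
$$
The last integral is $O(r^{-1/2}\bar H(1+\phi))$, and $r^2\int_{\partial B_r}|\partial_rV|^2\geqslant J^2\bar H$. Inserting this in $r\phi'=r^2D'/\bar H-(n-2)\phi-2J\phi$, we get
\begin{equation}\label{fr}
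 r\phi'\geqslant2\omega(\phi+\omega-2)-C\sqrt r(1+\phi+\omega)^2 .
\end{equation}

Let $N=r^{-4}H$ and $G=N(\phi-2)$. The functions $r^{-2}v(r\,\cdot)$ tend in $C^1$ to a harmonic quadratic form, so $N$ is bounded and $G(0+)=0$. By (\ref{fr}), for small $r$,
$$
 rG'\geqslant N\big[2(\phi+\omega-2)^2-C\sqrt r(1+\phi+\omega)^2\big]\geqslant-C\sqrt rN .
$$
With $N^*(r)=\sup_{s\leqslant r}N(s)$ this gives $G\geqslant-C\sqrt rN^*$, and then $rN'=2N(J-2)\geqslant-C\sqrt rN^*$. Integrating, $N^*\leqslant2N$ for $r\leqslant r_1$. Therefore $\phi\geqslant2-C\sqrt r$, and (\ref{fr}) becomes
$$
 r\phi'\geqslant\omega^2-C\sqrt r(1+\phi)^2 .
$$
So $(1+\phi)^{-1}-C\sqrt r$ is nonincreasing, and $\lambda=\phi(0+)\geqslant2$ exists. Since $H\geqslant\vartheta^2r^{2m}$, we have $\lambda\leqslant m$. It follows that $J\geqslant\lambda-C\sqrt r$ and $\int_0\omega^2\,dr/r<\infty$. These give the two assertions. \ok

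\stm{Lemma 2.4}{At a singular point of rank one, one of the following holds.

$(1)$ (Finite order $\lambda$.) There are $U=U_m[\psi,f]$ and $\lambda\in[3,m)$ such that $A(\rho)=\|u-U\|_\rho$ satisfies $A(s\rho)/A(\rho)\to s^\lambda$ as $\rho\to0$, and $A(s)\leqslant C(s/\rho)^\lambda A(\rho)$ for small $s\leqslant\rho$. Moreover, $(u-U)(\rho\,\cdot)/A(\rho)$ is precompact in $L^2_{\rm loc}(\R^n)$ as $\rho\to0$, with all limits in $\cQ_\lambda$.

$(2)$ (Infinite order.) There is a formal series $\psi$ such that $\|u-U_m[\psi,f]\|_\rho=O(\rho^{m+1})$ for every $m$.

Points of order $3$ are called cubic. All other points of rank one are degenerate.}

\pf Fix $m$, take $\vartheta=1$, and start with $\psi=0$. By $(O4)$, $\lambda>2$. If $\lambda=m$, then $\|v\|_\rho=O(\rho^m)$. Suppose $\lambda<m$. Then $r^{2m}=o(H)$. By Lemmas 2.2 and 2.3 and $(S1)$, the limits of $v(r\,\cdot)/H(r)^{1/2}$ are nonzero $\lambda$-homogeneous Signorini solutions. They are even if $\lambda$ is not an integer, so $\lambda\geqslant3$ by $(S2)$.

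Let $\lambda$ be an integer. For an odd harmonic polynomial $P$, homogeneous of degree $\lambda$, put $a_P(r)=r^{-\lambda}\int_{\partial B_1}v(r\,\cdot)P$. Then $a_P'=r^{1-n-2\lambda}\int_{B_r}P\Delta v$. By Lemma 2.2, $|\Lambda\cap B_r|\leqslant Cr^{n-2}H^{1/2}$, and $U=|v|\leqslant Cr^3$ on $\Lambda\cap B_r$. So $|x_n|\leqslant Cr^{3/2}$ and $|P|\leqslant Cr^{\lambda+1/2}$ there. Hence $|a_P'|\leqslant Cr^{-1/2-\lambda}H^{1/2}$, and
$$
 |a_P(r)-a_P(0+)|\leqslant C\sqrt r\;r^{-\lambda}H(r)^{1/2}.
$$
By (\ref{change}) we can modify $\psi$ in degree $\lambda-1$ so that all $a_P(0+)$ vanish, while $\|v\|_\rho$ remains $O(\rho^\lambda)$. Then either $\lambda$ increases, or it stays the same and all limits are even.

After finitely many steps we reach (1), or else $\|v\|_\rho=O(\rho^m)$. If the latter happens for every $m$, the polynomials $\psi$ are consistent by (\ref{change}), and (2) holds.

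At a point which is not cubic, $\|v\|_\rho=O(\rho^{3+\alpha})$ for some $\alpha\in(0,1)$. Then $\|\nabla v\|_\rho=O(\rho^{2+\alpha})$ by Caccioppoli's inequality. For $h\in\Pi$, the function $h\cdot\nabla U-(h\cdot\nabla f(0))U$ has no linear part, and its quadratic part is harmonic and vanishes on $\Pi$. This part equals $-x_n\,b\cdot x$ for some $b\in\Pi$. Then $\|Y_{h,b}\|_\rho=O(\rho^{2+\alpha})$. \ok

\section{Differences of two solutions}

In this section we show that a difference of solutions which decays slowly at one scale continues to do so at smaller scales. We also produce many such differences.

Let $u_1,u_2$ be normalized solutions with $|f_1-f_2|\leqslant\delta|x|$, and let $w=u_1-u_2$. Kato's inequality gives $\Delta|w|\geqslant\frac12|\chi_{\Lambda_1}-\chi_{\Lambda_2}|-\delta|x|$ near $0$. Hence, for $s<2$,
\begin{equation}\label{kato}
 \sup_{B_{s\rho}}|w|+\rho\|\nabla w\|_{s\rho}+\rho^{2-n}|(\Lambda_1\triangle\Lambda_2)\cap B_{s\rho}|\leqslant C_s(\|w\|_{2\rho}+\delta\rho^3).
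\end{equation}

Let $Z$ be a subspace of dimension $\leqslant n-2$, or one of the cones $Z_q$. Consider the $H^1_{\rm loc}$ functions in a ball which are harmonic off $Z$ and vanish q.e. on $Z$. Each is a sum of homogeneous such functions, which are orthogonal on spheres and come from the Dirichlet eigenfunctions of $\partial B_1\setminus Z$. Their degrees, counted with multiplicity, are called the {\em exponents} of $Z$.

\stm{Lemma 3.1}{If $Z$ is a subspace, its exponents are integers, and $n+1$ of them are $\leqslant1$. If $q\in\cQ_3$, the exponents of $Z_q$ are integers, and $2n$ of them are $\leqslant2$. For each $\lambda>3$ there is $\eta>0$ such that every $Z_q$ with $q\in\cQ_\lambda$ has at least $n(n+1)$ exponents $\leqslant3$, and none in $(3,3+\eta]$.}

\pf In the first case $Z$ is removable, and in the second $Z_q=\Pi$. For the third put $\ell=n(n+1)/2$. The odd functions are the odd harmonic polynomials, and $\ell$ of their exponents are $\leqslant3$. The even exponents $\nu_1\leqslant\nu_2\leqslant\cdots$ lie between those for $Z=\varnothing$ and those for $Z=\Pi$. Hence $\nu_\ell\leqslant3\leqslant\nu_{\ell+1}$.

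If $\lambda$ is an even integer, $Z_q$ has zero capacity and all exponents are integers. Otherwise $z_q\not\equiv0$, so $Z_{q'}$ contains a fixed relatively open cone of $\Pi$ for all $q'$ near $q$. A Dirichlet condition on this cone makes $\nu_{\ell+1}>3$. Indeed, in the contrary case the min-max principle would produce a nonzero even harmonic cubic polynomial vanishing on the cone, which is impossible. Since $\cQ_\lambda$ is compact, the lemma follows. \ok

We say that $u$ is {\em $(\lambda,\eps)$-conical at scale $\rho$, with amplitude $A$,} if $\rho^m\leqslant A\leqslant\rho^{5/2}$ and
$$
 \|(u-U)(\rho\,\cdot)-Aq\|_2\leqslant\eps A
$$
for some $U=U_m[\psi,f]$ and some $q\in\cQ_{\lambda'}$ with $|\lambda'-\lambda|\leqslant\eps$. Here $\|\cdot\|_2$ is the norm $\|\cdot\|_\rho$ with $\rho=2$. At a point of finite order $\lambda$ this holds for every $\eps$ and all small $\rho$.

\stm{Lemma 3.2}{Fix $m$, and a bound $M$ for the polynomials $\psi_i$ and the $C^m$ norms of $f_i$. In each of the following cases there is $\eps>0$, depending on $m,M,\tau,\lambda$, for which the implication below holds whenever $\rho\leqslant\eps$.

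$({\rm I})$ $1<\tau<2$, and both contact sets in $B_{2\rho}$ lie within $\eps\rho$ of a subspace of dimension $n-2$.

$({\rm II})$ $2<\tau<3$, $u_2$ is $(3,\eps)$-conical at scale $\rho$ with amplitude $A$, and $\|w\|_\rho\leqslant\eps A$.

$({\rm III})$ $\lambda>3$, $\tau=3+\eta<\min\{4,\lambda\}$ with $\eta$ as in Lemma 3.1, and both $u_i$ are $(\lambda,\eps)$-conical at scale $\rho$.

If $|f_1-f_2|\leqslant\delta|x|$ in $B_{2\rho}$, $\delta\rho^3\leqslant\eps\|w\|_\rho$ and $\|w\|_{2\rho}\leqslant2^\tau\|w\|_\rho$, then $\|w\|_\rho\leqslant2^\tau\|w\|_{\rho/2}$.}

\pf Take a sequence of counterexamples with $\eps\to0$; we omit the index. Put $a=\|w\|_\rho$. By (\ref{kato}), a subsequence of $w(\rho\,\cdot)/a$ converges weakly in $H^1_{\rm loc}(B_2)$ to some $\hat w$ with $\|\hat w\|_1=1$. The function $\Psi(s)=s^{-2\tau}\|\hat w\|_s^2$ satisfies $\Psi(2)\leqslant\Psi(1)$ and $\Psi(1/2)\leqslant\Psi(1)$. We shall show that
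\begin{equation}\label{sum}
 \|\hat w\|_s^2=\sum_ic_is^{2\nu_i},\qquad c_i\geqslant0,\quad\nu_i\neq\tau .
\end{equation}
This implies $\Psi(2)+\Psi(1/2)>2\Psi(1)$, a contradiction.

In case (I), $\hat w$ is harmonic, so (\ref{sum}) holds. In the other cases let $U_i$ and $A_i$ be as in the definition of conical.

Suppose first that $a=o(A_2)$, as is always the case in (II). Then $(u_i-U_2)(\rho\,\cdot)/A_2$ tends to the same $q\in\cQ_\lambda$ for $i=1,2$. By Lemma 2.2 (1), $\hat w$ is harmonic off $Z_q$. Since $w=0$ on $\Lambda_1\cap\Lambda_2$, (\ref{kato}) shows that the local integrals of $|w(\rho\,\cdot)|/a$ against the measure $\mu$ of $u_2$ are $O(a/A_2)$. By Lemma 2.2 (2), $\hat w=0$ q.e. on $Z_q$. So (\ref{sum}) follows from Lemma 3.1. The case $a=o(A_1)$ is symmetric.

It remains to treat (III) when $A_1+A_2\leqslant Ca$. Then $T=(U_1-U_2)(\rho\,\cdot)/a$ is bounded in $L^2(B_2)$, and $\Delta T=\kappa\rho^2T+o(1)$. So $T$ converges in $C^1_{\rm loc}$ to a harmonic function. On the graph of $\psi_1$ we have $U_1=|\nabla U_1|=0$ and $U_2\leqslant C|\nabla U_2|^2$. Thus $|T|\leqslant Ca\rho^{-2}|\nabla T|^2$ on the rescaled graph. As $a\leqslant C\rho^{5/2}$, the limit of $T$ vanishes on $\Pi$ and is odd. Hence $\hat w$ is the sum of an odd harmonic function and an even $\lambda$-homogeneous function, and (\ref{sum}) holds. \ok

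Fix a linearly independent sequence $F_1,F_2,\ldots$ in $C_c^\infty(\Omega)$ such that, for every open $G\subseteq\Omega$, those $F_i$ which are supported in $G$ span a dense subspace of $L^2(G)$. Below, a {\em rational subspace} is one spanned by finitely many rational combinations of the $F_i$. We use any norm $|\cdot|$ on it.

\stm{Lemma 3.3}{Let $0$ be a singular point of $u=u_{f,t}$ which has rank $\geqslant2$, is cubic, or has finite order $\lambda>3$. Let $(k,d)$ be $(1,n+1)$, $(2,2n)$ or $(3,n(n+1))$, respectively, and let $\tau>k$. For arbitrarily small $\rho_1$ there are $c>0$ and a rational subspace $E$ of dimension $d$, whose elements vanish in $B_{3\rho_1}$, with the following property. If $(f_1,t')$ and $(f_2,t')$ are close to $(f,t)$ and $F=f_1-f_2\in E$, then $w=u_{f_1,t'}-u_{f_2,t'}$ satisfies
\begin{equation}\label{cone}
 \|w\|_{\rho_1}\geqslant c|F|,\qquad\|w\|_{2\rho_1}\leqslant2^\tau\|w\|_{\rho_1}.
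\end{equation}}

\pf For $F$ supported in $O=\{u>0\}$, let $\mathcal W(F)$ be the set of $w\in H^1_0(\Omega)$ such that
$$
 Lw=F\ \mbox{ in }O,\qquad w=0\ \mbox{ a.e. on }\Lambda,\qquad\int|\nabla w|^2\leqslant-\int Fw .
$$
As the data tend to $(f,t)$, the quotients $w/|F|$ are bounded in $H^1_0$ and in $L^\infty$, and by Kato's inequality the contact sets converge in measure. So their limits lie in $\mathcal W(F_0)$, where $F_0$ is the limit of $F/|F|$. It therefore suffices to obtain strict inequalities in (\ref{cone}) for all $w\in\mathcal W(F)$ and $0\neq F\in E$.

Choose $\rho_j\to0$. Let $Z=\ker p$ if $k=1$. Otherwise let $Z=Z_q$, where $q$ is a limit along $\rho_j$ in Lemma 2.4. By Lemma 3.1, $d$ homogeneous functions with exponents $\leqslant k$ span a space whose elements satisfy $\|\Phi\|_2\leqslant2^k\|\Phi\|_1$. Let $\zeta\in C_c^\infty(B_5)$ equal $1$ on $B_4$. Off $Z$, the function $G=\Delta(\zeta\Phi)$ is in $L^2$ and vanishes in $B_4$.

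The sets $\Lambda/\rho_j$ eventually leave every compact subset of $\R^n\setminus Z$. So we can choose $F^j$ in a rational subspace, linearly in $\Phi$ and supported in $O\cap(B_{5\rho_j}\setminus\overline B_{3\rho_j})$, such that $\rho_j^2F^j(\rho_j\cdot)\to G$ in $L^2$.

Let $w_j\in\mathcal W(F^j)$. By Sobolev's inequality, $w_j(\rho_j\cdot)$ is bounded in $\dot H^1(\R^n)$. Any weak limit $z$ satisfies $\Delta z=G$ off $Z$ and $\int|\nabla z|^2\leqslant-\int Gz$. It vanishes q.e. on $Z$, by Lemma 2.2 (2) when $k>1$. Testing the equations for $z$ and $\zeta\Phi$, we find
$$
 \int|\nabla(\zeta\Phi)|^2=-\int G\zeta\Phi=\int\nabla z\cdot\nabla(\zeta\Phi)=-\int Gz .
$$
Hence $\int|\nabla(z-\zeta\Phi)|^2\leqslant0$, and $z=\Phi$ in $B_2$. The same argument applies when $\Phi$ varies with $j$ in the unit sphere of the $d$-dimensional space. So $\rho_1=\rho_j$ works for large $j$. \ok

\stm{Lemma 3.4}{Assume that all singular points of rank one of $u=u_{f,t}$ are cubic. Let $\theta_j\to0+$ and $(t_j-t,f_j-f)/\theta_j\to(\dot t,F)$ in $\R\times C(\overline\Omega)$. Then $(u_{f_j,t_j}-u)/\theta_j$ converges in $L^2(\Omega)$ to the unique $w=w_{\dot t,F}\in H^1(\Omega)$ with
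$$
 Lw=F\ \mbox{ in }\{u>0\},\qquad w=\dot tg\ \mbox{ on }\partial\Omega,\qquad w=0\ \mbox{ q.e. on }\Lambda .
$$}

\pf As in the last proof, the quotients are bounded in $H^1$, and any limit $w$ satisfies the first two conditions and vanishes a.e. on $\Lambda$. For q.e. $y$ we have $w(y+\rho\,\cdot)\to w(y)$ in $H^1_{\rm loc}$ as $\rho\to0$; see \cite[Sections 2.4, 4.7 and 4.8]{EG}. At such a $y\in\Lambda$ we get $w(y)=0$ if $y$ is an interior or regular point, since $\Lambda$ has positive density there. If $y$ is cubic, the same follows from Lemma 2.2 (2). The remaining points have zero capacity by $(O2)$. \ok

\section{Points of high order}

In this section we show that, after a small perturbation of $f$, every point of rank one is cubic. A compact interval $I\subseteq(0,\infty)$ is fixed.

\stm{Lemma 4.1}{There is a dense open set of $f\in\mathscr F$ for which no $u_{f,t}$ with $t\in I$ has a point of infinite order.}

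\pf Fix $f\in\mathscr F$ and an even integer $K\geqslant2$. Put
$$
 \Theta(x)=\cos x_1+\cos2x_2,\qquad\vartheta=\rho^{K+1/2}.
$$
Then $f+\vartheta\Theta(\cdot/\rho)\to f$ in $C^K$ as $\rho\to0$. Since $K$ is arbitrary, it suffices to show that for small $\rho$ a neighborhood of this function has the required property.

If not, there are $\rho_j\to0$ and $f_j=f+\vartheta_j\Theta(\cdot/\rho_j)+r_j$, with $\|r_j\|_{C^j}\leqslant\rho_j^{K+1}$, which have points of infinite order. We normalize at these points, denote the solutions by $u_j$, and often omit the index $j$. Let $\psi_i$ be the homogeneous terms of the series $\psi$, and $\psi^{(i)}$ its truncation at degree $i$.

{\em Step 1: a uniform expansion.} Put $m=K+2$. The $f_j$ are bounded in $C^{K,1/2}$, so the hypothesis of Lemma 2.3, with truncation parameter $1$, holds uniformly for bounded polynomials. By (\ref{change}), for $2\leqslant i\leqslant m-1$,
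\begin{equation}\label{ind}
 u_j-U_m[\psi^{(i-1)},f_j]=P+O(|x|^{i+2}),\qquad\partial_nP=-\psi_i\ \mbox{ on }\Pi,
\end{equation}
in the sense of the norms $\|\cdot\|_s$. If $\psi^{(i-1)}$ is bounded, Lemma 2.3 bounds $\|\cdot\|_s$ of the left side by $Cs^{i+1}$, and so $\psi_i$ is bounded. By induction $U^0=U_m[\psi^{(m-1)},f_j]$ has bounded coefficients, and $\|u_j-U^0\|_s\leqslant Cs^m$. We claim that
\begin{equation}\label{half}
 \|u_j-U^0\|_s\leqslant Cs^{m+1/2}\qquad(s\leqslant r_1).
\end{equation}
The supremum $N_j$ of $s^{-m-1/2}\|u_j-U^0\|_s$ is attained at some $s_j>0$, because the norm is $O(s^{m+1})$ for each $j$. If $N_j\to\infty$, then $s_j\to0$. Lemma 2.2 with $A_j=N_js_j^{m+1/2}$ then yields a nonzero Signorini solution $v$ with $\|v\|_R\leqslant R^{m+1/2}$ for all $R>0$. By $(S1)$ it is even and homogeneous of degree $m+1/2$. As $m$ is even, this contradicts $(S2)$.

{\em Step 2: the limit at scale $\rho$.} Put $\tilde u=\rho^{-2}u_j(\rho\,\cdot)$, $\tilde U^0=\rho^{-2}U^0(\rho\,\cdot)$, $\tilde f=f_j(\rho\,\cdot)$ and $\tilde L=\Delta-\kappa\rho^2$. By (\ref{half}), $\|\tilde u-\tilde U^0\|_R\leqslant C\vartheta R^{m+1/2}$ for $R\leqslant r_1/\rho$. The polynomial $\tilde L\tilde U^0$ is the Taylor polynomial of $\tilde f$ of degree $K$, plus terms with coefficients $O(\rho^{K+1})$. So along a subsequence, in $C^\infty_{\rm loc}$,
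$$
 (\tilde f-\tilde L\tilde U^0)/\vartheta\to S=c\cos(k_1\cdot x+\theta_1)+c\cos(k_2\cdot x+\theta_2)+\mbox{a polynomial},
$$
where $c>0$, $|k_1|=1$, $|k_2|=2$ and $k_1\perp k_2$. Let $\Phi$ be the entire solution of $\Delta\Phi=S$ with zero Cauchy data on $\Pi$. Up to a polynomial, its even part is
$$
 c\sum_{i=1,2}|k_i|^{-2}\cos(k_i'\cdot x'+\theta_i)\big(\cosh(|k_i'|x_n)-\cos(k_{i,n}x_n)\big).
$$
At least one $k_i'$ is nonzero, and the two amplitudes differ. So the even part of $\Phi$ grows exponentially. On the other hand, by Lemma 2.2, $(\tilde u-\tilde U^0)/\vartheta$ converges to a function $v$ of polynomial growth, and $v-\Phi$ is a Signorini solution.

{\em Step 3: the order of the limit.} Fix $m'>m$. Let $\tilde\psi=\rho^{-1}\psi(\rho\,\cdot)$, and form approximate solutions with the operator $\tilde L$. Note that $\tilde U^0=U_{m'}[\tilde\psi^{(m-1)},\tilde L\tilde U^0]$.

Let $m\leqslant i\leqslant m'$, and suppose $\tilde\psi_m,\ldots,\tilde\psi_{i-1}$ are $O(\vartheta)$. Then $\tilde U=U_{m'}[\tilde\psi^{(i-1)},\tilde f]$ differs from $\tilde U^0$ by coefficients $O(\vartheta)$. Hence $|\tilde L\tilde U-\tilde f|\leqslant C\vartheta|x|^{m'-1}$ and $|\tilde u-\tilde U|\leqslant C\vartheta$ in $B_1$. If $i<m'$, Lemma 2.3 with parameter $\vartheta$, together with the analogue of (\ref{ind}), gives $\tilde\psi_i=O(\vartheta)$. By induction we reach $i=m'$, where Lemma 2.3 gives $\|\tilde u-\tilde U\|_s\leqslant C\vartheta s^{m'}$.

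A subsequence of $(\tilde U-\tilde U^0)/\vartheta$ converges to a polynomial $P'$. It satisfies $P'=0$ on $\Pi$, $\Delta P'=S+O(|x|^{m'-1})$ and $\|v-P'\|_s=O(s^{m'})$. The even part of $P'-\Phi$ has zero Cauchy data on $\Pi$, so it is $O(|x|^{m'+1})$. Since $m'$ is arbitrary, the even part of $v-\Phi$ vanishes to infinite order. By $(S1)$ it is zero. This contradicts Step 2. \ok

Given $f_*\in\mathscr F$ and a neighborhood of it, multiply the $F_i$ by small rational numbers so that
$$
 f_a=f_*+\sum_ia_iF_i,\qquad a\in\mathscr A=[-1,1]^{\mathbf N},
$$
converges uniformly in $C^\infty$ and lies in that neighborhood. We give $\mathscr A$ the product of the normalized Lebesgue measures.

\stm{Lemma 4.2}{For almost every $a\in\mathscr A$, no $u_{f_a,t}$ with $t\in I$ has a point of finite order greater than $3$.}

\pf Fix $m$, $M$ and $\lambda\in(3,m)$, and put $\alpha=\min\{1,(\lambda-3)/2\}$. Take $\eta$ as in Lemma 3.2 (III), so small that
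\begin{equation}\label{dim}
 n^2+1<(1-2\eta/\alpha)\,n(n+1),
\end{equation}
and let $\eps<\alpha$ be given by that lemma. For $\rho_0\leqslant\eps$ let $\mathcal K$ be the set of $(y,R,\psi,t,a)$ with the following property: ${\rm dist}(y,\partial\Omega)\geqslant1/M$, $t\in I$, $\psi$ has degree $<m$ and is bounded by $M$, and $u_{f_a,t}$, normalized at $y$ in the frame $R$, is $(\lambda,\eps)$-conical at every scale $\rho\leqslant\rho_0$, with this $\psi$ and with amplitude $\leqslant\rho^{3+\alpha}$.

The set $\mathcal K$ is compact. By Lemma 2.4 and Lindel\"of's theorem, countably many such sets contain all points of finite order $>3$. For the same reason it suffices to show that each such point has a compact neighborhood in $\mathcal K$ whose projection to $\mathscr A$ is null.

Take $\rho_1\leqslant\rho_0$ and $E$ from Lemma 3.3, with the exponent $3+\eta/2$. Consider two elements of a small neighborhood with $F=f_{a_1}-f_{a_2}\in E$. Let $\delta>0$ be a small number which bounds the differences of their $y$, $R$, $t$, and of the quadratic parts of their $\psi$. We claim that
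\begin{equation}\label{hol}
 |F|\leqslant\delta^{1-2\eta/\alpha}.
\end{equation}
Suppose not, and let $w$ be the difference of the two normalized solutions. Changing $y$, $R$ and $t$ changes a normalized solution by $O(\delta)=o(|F|)$. So (\ref{cone}) holds for $w$ with $\tau=3+\eta$ and a smaller $c$. The normalized right-hand sides differ by at most $C\delta|x|$ in $B_{2\rho_1}$.

Let $\rho$ be a dyadic multiple of $\rho_1$ comparable to $\delta^{1/\alpha}$. By induction on the dyadic scales $s\in[\rho,\rho_1]$, Lemma 3.2 gives
$$
 \|w\|_s\geqslant c|F|s^{3+\eta}\geqslant c'\rho^{-\eta}\delta s^3 .
$$
This lower bound also supplies the hypothesis on $\delta s^3$ at each step. On the other hand,
$$
 \|w\|_\rho\leqslant\|U_1-U_2\|_\rho+C\rho^{3+\alpha}\leqslant C(\delta\rho^3+\rho^4+\rho^{3+\alpha})\leqslant C\delta\rho^3 .
$$
For small $\delta$ this is a contradiction, and (\ref{hol}) follows.

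The quantities $y$, $R$, $t$ and the quadratic part of $\psi$ range in a manifold of dimension $n^2+1$. By (\ref{hol}), each slice of the projection parallel to $E$ is a H\"older image of a subset of this manifold. By (\ref{dim}) its dimension is less than $n(n+1)=\dim E$. Fubini's theorem completes the proof. \ok

\section{The finiteness theorem}

In this section we bound the tangent cone of the set of singular configurations, and deduce the main result. A cubic point can be approached by singular points of higher rank. To control these we need a Liouville theorem.

\stm{Lemma 5.1}{Let $v$ be a Signorini solution in $\R^n$ and $q\in\cQ_3$. Assume $\|v\|_\rho=O(\rho^2)$ as $\rho\to0$, and $\|v-q\|_\rho=O(\rho^{9/4})$ as $\rho\to\infty$. Then $v=q+x_n\,b\cdot x$ for some $b\in\Pi$.}

\pf The odd part of $v$ is harmonic, so it has the stated form. We may thus assume that $v$ is even. Let $Q$ be as in $(S2)$. We first prove the following:
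\begin{equation}\label{claim}
 \mbox{if }Y=c(3v-x\cdot\nabla v)+e\cdot\nabla v,\ e\in\Pi,\mbox{ and }\|Y\|_\rho=O(\rho^{5/4})\mbox{ as }\rho\to\infty,\mbox{ then }Y=0 .
\end{equation}
The function $Y$ is continuous and even. It vanishes on the contact set of $v$ and is harmonic elsewhere. Suppose both $Y^+$ and $Y^-$ are nonzero, and put $J_\pm(\rho)=\int_{B_\rho}|\nabla Y^\pm|^2|x|^{2-n}$. By the computation of Alt, Caffarelli and Friedman \cite{ACF}, $\rho J_\pm'\geqslant2\nu_\pm J_\pm$. Here $\nu_\pm(\nu_\pm+n-2)$ is the Rayleigh quotient of $Y^\pm(\rho\,\cdot)$ on $\partial B_1$.

As $\rho\to\infty$, $\rho^{-3}v(\rho\,\cdot)\to q$ in $C^1$ up to $\Pi$. So $Y(\rho\,\cdot)$ vanishes on the equator outside a shrinking neighborhood of $\ker Q$. The first two even exponents of $\Pi$ are $1$ and $2$. Since $Y^\pm$ are even and have disjoint supports, $\liminf(\nu_++\nu_-)\geqslant3$. Thus $J_+J_-\geqslant c\rho^{11/2}$ for large $\rho$. But the growth of $Y$ gives $J_+J_-\leqslant C\rho^5$. Hence $Y$ has one sign.

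By $(S1)$ and $(S2)$, every limit of $s^{-2}v(s\,\cdot)$ as $s\to0$ is an even quadratic form. So $Y(se_n)=o(s)$, and Hopf's lemma in $\{x_n>0\}$ gives $Y=0$. This proves (\ref{claim}).

If $e\in\ker Q$, then $e\cdot\nabla v=e\cdot\nabla(v-q)$ has the required growth, by Caccioppoli's inequality for $v-q$. So $v$ is constant in these directions. Dropping them, we may suppose that $Q$ is positive definite. Then $v=0$ on $\Pi$ outside a compact set. By odd reflection, in $\{x_n>0\}$ the function $v$ is an odd harmonic polynomial plus a harmonic function decaying at infinity. That polynomial is $q+x_n(\ell\cdot x'+c)$ for some $\ell$ and $c$. Since $Q$ is definite, it equals $q(x-y)+c'x_n$ for some $y\in\Pi$.

Now $Y=3v-(x-y)\cdot\nabla v$ grows at most linearly, so it vanishes by (\ref{claim}). Therefore $v$ is homogeneous about $y$, and $v=q(\cdot-y)$. Finally, $v(se_n)=-Q(y)s+O(s^3)$ must be $O(s^2)$, so $y=0$. \ok

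\stm{Lemma 5.2}{Assume that all singular points of rank one of $u=u_{f,t}$ are cubic. Normalize $u$ at a singular point $0$, let $k$ be as in Definition 2.1, and let $k<\tau\leqslant k+\frac14$. Let $y_j$ be singular points of $u_{f_j,t_j}$. Assume $\theta_j\to0+$ and $(y_j,t_j-t,f_j-f)/\theta_j\to(h,\dot t,F)$, the last component in $C^\infty$. Then for some $b$ the function
\begin{equation}\label{Y}
 Y=Y_{h,b}+w_{\dot t,F}-F(0)u
\end{equation}
satisfies $\|Y\|_\rho=O(\rho^\tau)$.}

\pf Suppose this fails for every $b$. Let $u_{j,b}$ be $u_{f_j,t_j}$ normalized at $y_j$ in the frame $R_b$, and put $w_{j,b}=u_{j,b}-u$. We shall choose $b_j\to0$, with $b_j=0$ if $k=1$. Put $\delta_j=\theta_j+|b_j|$ and $w_j=w_{j,b_j}$. The normalized right-hand sides differ by at most $C\delta_j|x|$.

By Lemma 3.4, a subsequence of $w_j/\delta_j$ converges in $L^2$ near $0$. The limit $Y'$ is a positive multiple of some function (\ref{Y}), or else $Y'=Y_{0,b}$ with $b\neq0$. In the second case $\|Y'-x_n\,b\cdot x\|_\rho=o(\rho^2)$. In both cases $\rho^{-\tau}\|Y'\|_\rho$ is unbounded. Let $\rho_i=2^{-i}\rho_0$. At an index where $\rho_i^{-\tau}\|Y'\|_{\rho_i}$ exceeds $1$ and all its previous values, the corresponding scale $\rho_*$ satisfies
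\begin{equation}\label{start}
 \|w_j\|_{2\rho_*}\leqslant2^\tau\|w_j\|_{\rho_*},\qquad\|w_j\|_{\rho_*}\geqslant\delta_j\rho_*^\tau\qquad\mbox{for large }j .
\end{equation}
We can take $\rho_*$ as small as we wish. Since $\tau<3$, the hypothesis on $\delta_j\rho^3$ in Lemma 3.2 then holds, and it persists under iteration.

Let $k=1$. By $(O3)$, hypothesis (I) holds at all scales below $\rho_*$. Iteration gives $\|w_j\|_{\rho_i}\geqslant\delta_j\rho_i^\tau$ for all large $i$. This is impossible, because $w_j=O(|x|^2)$.

Let $k=2$. Take $U$ and $A(\rho)$ from Lemma 2.4, and $\eps$ from Lemma 3.2 (II). Choose $\rho_0$ so that $u$ is $(3,\eps)$-conical with amplitude $A(\rho)$ for all $\rho\leqslant\rho_0$. For $|b|\leqslant1$ let $i_j(b)\leqslant\infty$ be the largest index such that
$$
 \|w_{j,b}\|_{\rho_i}\leqslant\eps A(\rho_i)\qquad\mbox{for all }i\leqslant i_j(b).
$$
Choose $b_j$ to maximize $i_j(b)$; this is possible by compactness. Then $i_j(b_j)\geqslant i_j(0)\to\infty$. Any limit $b$ of $b_j$ satisfies $\|u\circ R_b-u\|_\rho=O(\rho^3)$, and so $b_j\to0$.

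Starting from (\ref{start}), we apply Lemma 3.2 (II) down to the index $i_j(b_j)$. Since $A(\rho)=O(\rho^3)$, this index is finite. Denote the corresponding scale by $s_j$, and put $A_j=A(s_j)$. We obtain
\begin{equation}\label{grow}
 \|w_j\|_{Rs_j}\leqslant CR^\tau A_j\quad(1\leqslant R\leqslant\rho_*/s_j),\qquad\delta_js_j^3=o(A_j).
\end{equation}
Along a subsequence, $(u-U)(s_j\cdot)/A_j\to q\in\cQ_3$. By Lemma 2.2, $(u_{j,b_j}-U)(s_j\cdot)/A_j$ converges to a Signorini solution $v$ in $\R^n$, and $\|v-q\|_R\leqslant CR^\tau$ for $R\geqslant1$.

The origin is a singular point of $u_{j,b_j}$. Apply Lemma 2.3 to this solution, with the same $\psi$ and its own right-hand side. This changes $U$ by $O(\delta_j|x|^3)$, which is negligible by (\ref{grow}). Since $\lambda\geqslant2$ in that lemma, we get $\|v\|_s=O(s^2)$ as $s\to0$. Lemma 5.1 now gives $v-q=x_n\,b\cdot x$.

Put $b_j'=b_j-A_js_j^{-2}b$. The functions $s_j^{-2}u_{j,b_j}(s_j\cdot)$ tend to $x_n^2/2$ in $C^1_{\rm loc}$. Hence
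$$
 w_{j,b_j'}(s_j\cdot)/A_j\to0\qquad\mbox{in }L^2_{\rm loc}(\R^n).
$$
For $R_0\leqslant R\leqslant\rho_*/s_j$, with $R_0$ large and independent of $j$, (\ref{grow}) gives
$$
 \|w_{j,b_j'}\|_{Rs_j}\leqslant C(R^\tau+R^2)A_j\leqslant\eps A(Rs_j),
$$
because $A(Rs_j)\geqslant cR^3A_j$. At scales $\geqslant\rho_*$, $w_{j,b_j'}$ tends to zero. So for large $j$ we have $\|w_{j,b_j'}\|_{\rho_i}\leqslant\eps A(\rho_i)$ for all $i\leqslant i_j(b_j)+1$. This contradicts the choice of $b_j$. \ok

\stm{Theorem 5.3}{Let $f\in\mathscr F$, and assume that all singular points of rank one of $u_{f,t}$ are cubic. If $y$ is a nondegenerate singular point of $u_{f,t}$, then $(y,t)$ is isolated in $\Sigma(f)$.}

\pf Otherwise Lemma 5.2, with $F=0$ and $\theta_j=|y_j-y|+|t_j-t|$, gives $(h,\dot t)\neq0$ and $b$ such that
$$
 \|Y_{h,b}+\dot t\,w\|_\rho=O(\rho^{k+1/4}),\qquad w=w_{1,0}.
$$
By comparison $u_{f,t'}\geqslant(t'/t)u_{f,t}$ for $t'>t$, so $w>0$ in $\{u>0\}$. For every $\theta>0$, this set contains the cone $\{{\rm dist}(x,\ker p)>\theta|x|\}$ near $0$. As $\theta\to0$, the degree of the positive homogeneous harmonic function of a component of this cone tends to $k-1$. Its angular part, multiplied by $|x|^{k-1/2}$, is then a subsolution for $L$ near $0$. Hence $w(r\xi)\geqslant cr^{k-1/2}$ for each unit vector $\xi\perp\ker p$.

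By interior estimates in the cone, $(Y_{h,b}+\dot tw)(r\xi)=O(r^k)$. Also
$$
 Y_{h,b}(r\xi)+Y_{h,b}(-r\xi)=O(r^k).
$$
This is clear for $k=1$, and for $k=2$ it follows from $\|u-x_n^2/2\|_\rho=O(\rho^3)$. So $\dot t=0$ and $h\neq0$, and the point is degenerate. \ok

The main result of this paper is the following.

\stm{Theorem 5.4}{Let $n\geqslant3$. There is a dense $G_\delta$ subset $\mathscr G$ of $\mathscr F$, in the $C^\infty$ topology, such that for $f\in\mathscr G$:

$(1)$ For every $t>0$, all singular points of $u_{f,t}$ are nondegenerate.

$(2)$ For every compact interval $I\subseteq(0,\infty)$, the set $\Sigma(f)\cap(\Omega\times I)$ is finite.

In particular, the free boundary is a smooth compact hypersurface, possibly empty, for all but finitely many $t\in I$. For the remaining $t$ it is smooth outside finitely many points.}

\pf Assume (1). By Lemma 2.4, all points of rank one are cubic. So $\Sigma(f)\cap(\Omega\times I)$ is discrete by Theorem 5.3, and it is compact by $(O1)$ and $(O3)$. Thus (1) implies (2). By Baire's theorem, it suffices to prove that the set $\mathscr G_I$ of $f$ without degenerate points for $t\in I$ is a dense $G_\delta$.

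For an integer $M$, consider the singular points at which $p$ has rank one or has second largest eigenvalue $\geqslant1/M$, and at which
$$
 \|Y_{h,b}\|_\rho\leqslant M\rho^{k+1/M}\qquad(\rho\leqslant1/M)
$$
for some $|h|=1$ and $|b|\leqslant M$. By $(O3)$, the set of $f$ having such a point with $t\in I$ is closed in $\mathscr F$. So $\mathscr G_I$ is a $G_\delta$.

To prove density, take any nonempty open subset of $\mathscr F$. By Lemma 4.1, we can choose the family $f_a$, $a\in\mathscr A$, inside it and without points of infinite order. By Lemma 4.2 there is a Borel set $\mathscr A_0$ of full measure on which all points of rank one are cubic, for $t\in I$. We show that $f_a\in\mathscr G_I$ for almost every $a\in\mathscr A_0$.

Let $y$ be a degenerate point of $u_{f_a,t}$ with $a\in\mathscr A_0$. There are a rational $\tau\in(k,k+\frac14]$, $h\neq0$ and $b$ such that
\begin{equation}\label{deg}
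 \|Y_{h,b}\|_\rho=O(\rho^\tau).
\end{equation}
Put $\tau'=(k+\tau)/2$, and take a small $\rho_1$ and $E$ from Lemma 3.3 with the exponent $\tau'$. For $F\in E$, apply Lemma 3.2 to $u_{f_a+sF,t}$ and $u_{f_a,t}$. Its hypotheses hold at any finite number of dyadic scales below $\rho_1$, once $s$ is small. Letting $s\to0$ and using Lemma 3.4, we get
\begin{equation}\label{rich}
 F(y)=0\quad\mbox{and}\quad\liminf_{\rho\to0}\rho^{-\tau'}\|w_{0,F}\|_\rho\geqslant c|F|\qquad\mbox{for all }F\in E,
\end{equation}
with some $c>0$. Here $\dim E=n+1$ if $k=1$, and $\dim E=2n$ if $k=2$.

There are countably many triples $(k,\tau,E)$. Fix one, and let $\mathcal S$ be the set of singular $(y,t,a)\in\Omega\times I\times\mathscr A_0$ of type $k$ which satisfy (\ref{deg}) and (\ref{rich}). These conditions are Borel, so the projection of $\mathcal S$ to $\mathscr A$ is a Souslin set and is measurable. Choose $N$ with $E\subseteq{\rm span}\{F_1,\ldots,F_N\}$, and fix $a_i$ for $i>N$. By Fubini's theorem, it is enough to show that the resulting slice $\mathcal S'\subseteq\R^{n+1+N}$ has a null projection to $\R^N$.

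At a point of $\mathcal S'$, the function (\ref{Y}) depends linearly on $(h,b,\dot t,F)$. These variables range in a space of dimension $\dim E+N$. By (\ref{rich}), the subspace on which $\|Y\|_\rho=O(\rho^\tau)$ meets $E$ only in $0$. So its dimension is at most $N$. Let $T$ be its image under the map which forgets $b$. By Lemma 5.2, $T$ contains the tangent cone of $\mathcal S'$ at this point. By (\ref{deg}), $T$ contains a vector $(h,0,0)\neq0$. Hence the projection of $T$ to $\R^N$ is not onto.

A set whose tangent cone at each point lies in a subspace of dimension $N$ is covered by countably many Lipschitz images of subsets of $\R^N$ \cite[3.3.5]{Fed}. At $\mathcal H^N$-almost every point of each piece, the approximate tangent plane has dimension $N$ and lies in the tangent cone. It therefore equals $T$, and the Jacobian of the projection vanishes there. By the area formula \cite[3.2.20]{Fed}, the projection of $\mathcal S'$ is null. \ok

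\noindent{\em Remark}.\ \ Since $u_{f,t}=t\,u_{f/t,1}$, Theorem 5.4 and $(O3)$ imply that, for a fixed boundary value, the free boundary is smooth for a dense open set of $f$. This is a statement of Schaeffer's type. Theorem 5.4 also controls the values of $t$ at which smoothness fails.

\section{The necrotic core of a tumor}

In this section we return to (\ref{tum}), and allow the survival threshold to depend on the position. Fix a constant $\hat\sigma_0>0$, and put
$$
 \mathscr T=\{\hat\sigma\in C^\infty(\overline\Omega):\ \hat\sigma-\Delta\hat\sigma>0\mbox{ in }\overline\Omega,\ \ \hat\sigma=\hat\sigma_0\mbox{ on }\partial\Omega\}.
$$
This set contains the constant threshold $\hat\sigma_0$. No assumption is made on the shape of the smooth domain $\Omega$.

\stm{Theorem 6.1}{Let $n\geqslant3$. For every $\hat\sigma$ in a dense $G_\delta$ subset of $\mathscr T$, and every compact interval $J\subseteq(\hat\sigma_0,\infty)$, there is a finite set $J_0\subseteq J$ with the following properties.

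$(1)$ For $\bar\sigma\in J\setminus J_0$, the boundary of the necrotic core is a smooth compact hypersurface, possibly empty. Its diffeomorphism type is constant on each component of $J\setminus J_0$.

$(2)$ For $\bar\sigma\in J_0$, it is smooth outside finitely many nondegenerate singular points.}

\pf The function $u=\sigma-\hat\sigma$ solves (\ref{ob}) with $\kappa=1$, $g=1$, $t=\bar\sigma-\hat\sigma_0$ and $f=\hat\sigma-\Delta\hat\sigma$. The map $\hat\sigma\mapsto f$ is a homeomorphism of $\mathscr T$ onto $\mathscr F$, so Theorem 5.4 applies. Regular free boundaries vary continuously in $C^1$ with the data \cite{Bla,PSU}. Hence their diffeomorphism type is locally constant on $J\setminus J_0$. \ok

\noindent{\em Remark}.\ \ The threshold was perturbed in an essential way in Lemma 4.1. We do not know whether Theorem 6.1 holds for a constant threshold and a generic domain $\Omega$.

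\end{document}
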